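# The Bray–Moore–Parisi formula for quantum mixed $p$-spin models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study mean-field quantum spin glasses whose random terms need not commute, such as the Heisenberg Sherrington–Kirkpatrick model. We prove that, at every positive temperature, they reduce to a single spin interacting with itself in imaginary time, as Bray and Moore predicted. The limiting free energy is a classical Parisi ground state energy plus an explicit one-spin term, evaluated at a solution of the Bray–Moore and Thouless–Anderson–Palmer equations. After a vanishing perturbation, the same solution gives the limit of the spin autocorrelation function. The proof does not require a path integral with positive weights.

*MSC:* 60K35, 82B44, 82B10. *Keywords:* quantum spin glass, free energy, dynamical mean-field theory.

## 1. Introduction and main result

The free energy of the classical Sherrington–Kirkpatrick model is given by the Parisi formula [22]. It was proved by Guerra [14] and Talagrand [26], and extended to all mixed $p$-spin models by Panchenko [20]. The quantum problem is almost as old as the formula. In 1980, Bray and Moore [7] predicted that a mean-field quantum spin glass reduces to one spin with a retarded self-interaction, whose kernel is determined by the autocorrelation function of that spin. Together with replica symmetry breaking, or with the Thouless–Anderson–Palmer (TAP) approach [5], this is the accepted physical theory; see [17].

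This picture has been made rigorous for commuting interactions in a transverse field. There Crawford [13] proved that the free energy converges, and Adhikari and Brennecke [1] and Manai and Warzel [18] obtained Parisi formulas. Such models have a path integral with positive weights, which turns them into classical vector spin glasses. In the Heisenberg model of [7] the weights are complex, so there is no Gibbs measure on paths to work with. For noncommuting interactions, zero-temperature questions are studied in [3, 4], and cavity methods for the fermionic Sachdev–Ye–Kitaev model are developed in [16, 24]. Here we prove the reduction to one spin for general quantum mixed $p$-spin models, including their glass phases.

Let $S=(S^1,\dots,S^r)$ be linearly independent traceless Hermitian matrices on $\mathbb C^d$ with $\|S^a\|\le1$, and let $h$ be Hermitian. A subscript $i$ denotes the copy acting on the $i$th factor of $(\mathbb C^d)^{\otimes N}$. For $2\le p\le P$, let $g_p$ be a centered Gaussian tensor in $(\mathbb R^r)^{\otimes p}$ whose law is invariant under permutations of the $p$ factors. For $I=\{i_1<\dots<i_p\}$, let $g_I$ be independent copies of $g_p$, and write $x_I=x_{i_1}\otimes\dots\otimes x_{i_p}$. Define
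$$
U_N(x)=\sum_{p=2}^P N^{-(p-1)/2}\sum_{|I|=p}g_I\cdot x_I,\qquad H_N=U_N(S)+\sum_{i\le N}h_i,\qquad F_N=\frac1N\mathbb E\log\operatorname{Tr}e^{H_N}. \tag{1.1}
$$
A dot denotes the sum of products of entries, without conjugation. The temperature is absorbed in $g_p$ and $h$. For $r\times r$ matrices $R$, put
$$
\xi(R)=\sum_p\frac1{p!}\,\mathbb E\,g_p\cdot R^{\otimes p}g_p,\qquad \theta(R)=R\cdot\nabla\xi(R)-\xi(R). \tag{1.2}
$$
If $S$ is the vector of Pauli matrices and $g_2$ is a Gaussian multiple of the identity, we get the Heisenberg model, with $\xi(R)=\beta^2R\cdot R/2$. Tensors with independent entries give random Pauli Hamiltonians.

The formula has a classical part and a quantum part. If the empirical measures of $x^N\in(\mathbb R^r)^N$ converge in the Wasserstein metric $W_2$ to the law of a random vector $X$, set
$$
\mathcal E(X)=\lim_{N\to\infty}\frac1N\mathbb E\max_{\pi}U_N\big(x^N_{\pi(1)},\dots,x^N_{\pi(N)}\big), \tag{1.3}
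$$
where the maximum is over permutations. This classical ground state energy is known; see Proposition 1 below.

For a Hermitian matrix $H$ and $0\le t_1<\dots<t_n<1$, let
$$
[X_1(t_1)\cdots X_n(t_n)]_H=\operatorname{Tr}\,e^{t_1H}X_1e^{(t_2-t_1)H}X_2\cdots X_ne^{(1-t_n)H}.
$$
Times are taken modulo one, and factors inside a bracket are always rearranged by increasing time. A *kernel* is a bounded matrix function on $(0,1)$ of the form $K(t)=\int e^{\omega t}\nu(d\omega)$, where $\nu$ takes positive semidefinite Hermitian values and $K(1-t)=K(t)^{\mathsf T}$. For a product $\mathbf X$ as above, define
$$
[\mathbf X]_{H,K}=\Big[\mathbf X\exp\Big(\frac12\int_0^1\!\!\int_0^1S(t)\cdot K(t'-t)S(t')\,dt\,dt'\Big)\Big]_H \tag{1.4}
$$
by expanding the exponential. We will see that $[1]_{H,K}>0$. For $\lambda\in\mathbb R^r$, put
$$
\varphi_K(\lambda)=\log[1]_{h+\lambda\cdot S,K},\qquad \langle\mathbf X\rangle_{\lambda,K}=e^{-\varphi_K(\lambda)}[\mathbf X]_{h+\lambda\cdot S,K}.
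$$
The Legendre transform $\varphi_K^*$ is bounded on the set $\mathbb B=\{\operatorname{Tr}\rho S:\rho\text{ a state on }\mathbb C^d\}$. Given a $\mathbb B$-valued random vector $X$ and a kernel $D$, let
$$
s=\mathbb EXX^{\mathsf T},\qquad K=\nabla\xi(s+D)-\nabla\xi(s),\qquad J=\nabla^2\xi(s)\Big[\int_0^1D\Big], \tag{1.5}
$$
$$
\mathcal P(X,D)=\mathcal E(X)-\mathbb E\varphi_K^*(X)-\frac12\int_0^1\big(\theta(s+D(t))-\theta(s)\big)\,dt. \tag{1.6}
$$

**Theorem 1 (The Bray–Moore–Parisi formula).** *There exist square integrable random vectors $m,\Lambda$ and a kernel $D$ such that*
$$
\lim_{N\to\infty}F_N=\mathcal P(m,D)
$$
*and, with $s,K,J$ defined by (1.5) for $X=m$, the following hold.*

(a) *The Bray–Moore equations:*
$$
m=\langle S\rangle_{\Lambda,K},\qquad s+D(t)=\mathbb E\langle S(0)S(t)^{\mathsf T}\rangle_{\Lambda,K}\quad(0<t<1).
$$

(b) *The TAP equation: there is a constant $C$ such that, for all $Z=f(\Lambda)$ with $\mathbb E|Z|^2\le1$,*
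$$
\mathcal E(m+Z)\ge\mathcal E(m)+\mathbb E(\Lambda+Jm)\cdot Z-C\,\mathbb E|Z|^2.
$$

(c) *If $\xi$ is convex on real matrices, as in the Heisenberg model, then*
$$
\mathcal P(m,D)=\max\{\mathcal P(X,D):X\in\mathbb B,\ \mathbb EXX^{\mathsf T}=s\}.
$$

**Theorem 2.** *One can attach auxiliary qubits to every site, through a nonrandom one-site coupling whose norm tends to zero as $N\to\infty$, so that the Gibbs state satisfies*
$$
\lim_{N\to\infty}\frac1N\sum_{i\le N}\mathbb E\langle S_i(0)S_i(t)^{\mathsf T}\rangle=s+D(t),\qquad 0<t<1,
$$
*for a triple $(m,\Lambda,D)$ as in Theorem 1.*

Up to the last term of (1.6), the maximum in (c) is the ground state energy of a classical model with self-overlap $s$ and one-site potential $-\varphi_K^*$. This is the quantity computed by the classical Parisi formula at zero temperature. For Ising spins, $D=1-s$ and $\varphi_K$ is $\log\cosh$ up to a constant, and (1.6) is the TAP functional of [11].

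Theorem 1 does not say which solution of (a)–(c) gives the free energy when there are several. In this respect it resembles the critical point representation of Chen and Mourrat [10] for classical nonconvex models. We do not obtain a selection rule.

## 2. Proof

We first add a small reward for magnetization and center the spins at a nearly optimal magnetization. All replica symmetry breaking is then contained in $\mathcal E$, and the centered model has small overlaps. This step adapts the uniform concentration idea of Subag [25] and Chen, Panchenko and Subag [12]. Next we compute the cavity increments of the centered model. The imaginary-time self-overlap is not an observable, so we read it from weakly coupled qubits. Finally, we show that all increments agree up to $O(\delta^{3/2})$ while the free energy is within $\delta$ of its upper limit. Since $\delta^{3/2}\ll\delta$, the free energy stays in this range, and the increments give its value.

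Constants $C$ depend only on the original $d$, $r$ and the laws of the $g_p$. "With high probability" means with probability tending to one. We write $\operatorname{Ent}$ for von Neumann entropy and use throughout that $\log\operatorname{Tr}e^H=\max_\rho(\operatorname{Ent}\rho+\operatorname{Tr}\rho H)$.

*Time-ordered products.* Let $\langle\mathbf X\rangle_H=[\mathbf X]_H/\operatorname{Tr}e^H$ and $\|\mathbf X\|=\prod_l\|X_l\|$. Hölder's inequality for Schatten norms gives
$$
|\langle\mathbf X\rangle_H|\le\|\mathbf X\|, \tag{2.1}
$$
also for complex times with ordered real parts. Suppose that $t_1$ is at distance at least $a\le1/2$ from the other times and that $X_1$ is Hermitian. Cauchy's estimate and the Araki–Lieb–Thirring inequality give, respectively,
$$
|\partial_{t_1}\langle\mathbf X\rangle_H|\le\frac{\|\mathbf X\|}a,\qquad |\langle\mathbf X\rangle_H|\le\big\langle|X_1|^{1/a}\big\rangle_H^{a}\prod_{l>1}\|X_l\|. \tag{2.2}
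$$
The Dyson expansion $[\mathbf X]_{H+V}=[\mathbf X\exp\int_0^1V(t)dt]_H$ and (2.1) show that each derivative of $\langle\mathbf X\rangle_H$ in $H$ is bounded by a multiple of $\|\mathbf X\|$. None of these bounds depends on $H$ or on the dimension.

For any Hermitian matrices $Y^a$, the function $\langle Y(0)Y(t)^{\mathsf T}\rangle_H$ is a kernel, as one sees in an eigenbasis of $H$. Kernels are closed under sums, tensor products and bounded pointwise limits. In particular, $K$ in (1.5) is a kernel.

**Lemma 1.** *For bounded families of kernels $K$, we have $\operatorname{Tr}e^H\le[1]_{H,K}\le C\operatorname{Tr}e^H$, and $\log[1]_{H,K}$ is convex in $H$. Each derivative of $\log[1]_{H,K}$ and of $[\mathbf X]_{H,K}/[1]_{H,K}$, with $\|\mathbf X\|\le1$, is bounded uniformly in $H$ and the dimension. Here $H$ carries the operator norm and $K$ the $L^1$ norm.*

**Proof.** Discretizing $\nu$, we may assume that $K(t)=\langle Y(0)Y(t)^{\mathsf T}\rangle$ for a finite system, since one qubit realizes a rank one pair of atoms at $\pm\omega$. Couple the spin to $n$ copies of this system by $n^{-1/2}\sum_j\gamma_jS\cdot Y_j$, with $\gamma_j$ independent standard Gaussians. By the Dyson expansion and Wick's formula, the expected partition function, divided by that of the $n$ copies, tends to $[1]_{H,K}$. The lower bound follows from Jensen's inequality, and log-convexity is preserved by expectations and limits. The remaining claims follow from the lower bound by applying (2.1) to the series (1.4). ∎

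Let $\psi=|0\rangle\langle1|$ act on an additional qubit. To attach a *probe* $(A,\omega)$ of strength $\eta$ is to add
$$
\omega\psi^*\psi-\log(1+e^\omega)+\eta A(\psi+\psi^*)
$$
to the Hamiltonian. Put $k_\omega(\tau)=e^{\omega\tau}/(1+e^\omega)$. The functions $k_0,k_1,\dots$ span a dense subspace of $C[0,1]$.

**Lemma 2.** *Let $H$ be obtained from $H_0$ by attaching such a probe and adding a term of norm at most $4\eta^2$. Suppose that $H_0$, $A$, $B$ and the factors of $\mathbf X$ act trivially on the qubit, and $\|A\|,\|B\|\le2$. Then, with an absolute implied constant,*
$$
\langle(B\psi)(t)\,\mathbf X\rangle_H=\eta\int_0^1k_\omega(\tau)\langle B(t)A(t+\tau)\,\mathbf X\rangle_H\,d\tau+O(\eta^2\|\mathbf X\|). \tag{2.3}
$$

**Proof.** Expand to first order around the decoupled qubit, for which $\langle\psi\rangle=\langle\psi(0)\psi(\tau)\rangle=0$ and $\langle\psi(0)\psi^*(\tau)\rangle=k_\omega(\tau)$. Restoring the coupling in the first order term costs $O(\eta^2\|\mathbf X\|)$. ∎

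*The classical model.* For $x\in(\mathbb R^r)^N$, let $\|x\|^2=N^{-1}\sum|x_i|^2$. We use two standard bounds, which hold with high probability. By a net argument,
$$
U_N/N\text{ and its first two derivatives in }\|\cdot\|\text{ are bounded on any fixed ball.} \tag{2.4}
$$
By the tail bound for Gaussian matrix series [28] and a union bound,
$$
\Big\|\sum_{|I|=p,\ I\cap A\ne\emptyset}N^{-(p-1)/2}g_I\cdot S_I\Big\|\le C\sqrt{|A|N}\quad\text{for all sets of sites }A. \tag{2.5}
$$

**Proposition 1.** *The limit (1.3) exists and is Lipschitz on bounded subsets of $L^2$. If $\xi$ is convex, then $\mathcal E$ is concave on each set of laws with a given matrix of second moments.*

Chen, Ho and Issa [9, Section 5] prove, for any $\xi$ and any temperature, that the classical free energy constrained to a given empirical measure on a finite set converges, and they identify its limit. For the convex case, see also [21]. Letting the temperature go to zero gives (1.3) for finitely supported laws, and (2.4) extends it to all laws. Concavity is the Guerra–Toninelli inequality [15] for two blocks with the same self-overlap. Our omission of repeated indices changes the covariance by $O(1)$ and affects neither statement.

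Write $\mathcal E(x)$ for the value at the empirical measure of $x$, and define the Taylor remainder
$$
U^m(x)=U_N(x)-U_N(m)-\nabla U_N(m)\cdot(x-m).
$$

**Lemma 3.** *Partition the sites into $k$ classes, independently of the disorder, with $k$ fixed. Let $\bar x$ be obtained from $x$ by averaging over each class. With high probability, for all $x\in\mathbb B^N$,*
$$
N^{-1}U^{\bar x}(x)\le\mathcal E(x)-\mathcal E(\bar x)+o(1).
$$

**Proof.** Let $\Omega$ be the orbit of $x$ under permutations that preserve the classes. By (2.4), Gaussian concentration and compactness of the set of empirical measures, it suffices to bound $\mathbb E\max_\Omega U^{\bar x}$ for $x$ with a bounded number of distinct coordinates. For $x,x'\in\Omega$, let $R=N^{-1}\sum_i(x_i-\bar x_i)(x'_i-\bar x_i)^{\mathsf T}$, and let $\bar s$ be the second moment matrix of $\bar x$. The covariance of $U^{\bar x}$ on $\Omega$ is
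$$
N\big(\xi(\bar s+R)-\xi(\bar s)-\nabla\xi(\bar s)\cdot R\big)+O(1).
$$
Its absolute value is at most $C(N|R|^2+1)$.

We first prove disorder chaos, following Latała's argument (see [27]) and Chatterjee [8]. Sample $x,x'$ from the Gibbs measures on $\Omega$, at inverse temperature $\beta$, of two copies of $U^{\bar x}$ with correlation $\zeta$. At $\zeta=0$ the samples are independent and uniform by symmetry. Concentration for random permutations then gives $\mathbb E\langle e^{aN|R|^2}\rangle\le C$ for some $a>0$. While its exponent is nonnegative, the quantity
$$
\mathbb E\big\langle\exp\big((a-4C\beta^2\zeta)(N|R|^2+1)\big)\big\rangle
$$
is nonincreasing in $\zeta$. Indeed, Gaussian integration by parts produces four covariances between samples of the two systems. The four overlaps have the same law, so the rearrangement inequality bounds each by the term containing $R$ itself. Hence $\mathbb E\langle|R|^2\rangle\to0$ for some $\zeta>0$. By the Hermite expansion, $\mathbb E\langle|R|^2\rangle$ is a power series in $\zeta$ with nonnegative coefficients of bounded sum. It therefore tends to zero for every $\zeta<1$.

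Now take one sample from each of $n$ Gibbs measures with disorders $\sqrt\zeta g+\sqrt{1-\zeta}\,g^l$, where the $g^l$ are independent copies of $g$. Let $Y$ be the maximum of $n^{-1}\sum_lU^{\bar x}(x^l)$ over $n$-tuples in $\Omega$ whose mutual overlaps satisfy $|R|\le1/n$. Taking $\beta$ large and $\zeta$ close to one shows that $\mathbb EY\ge\mathbb E\max_\Omega U^{\bar x}-o(N)$.

The variable $Y$ is a maximum of Gaussians of variance at most $CN/n$. Permuting the sites produces at most $k^N$ versions of $Y$. With high probability, all of them exceed $\mathbb EY-C_kN/\sqrt n$. Take the version for which the permuted $\bar x$ maximizes $U_N$. The average of $x^l-\bar x$ over an optimal tuple has norm at most $C/\sqrt n$, so by (2.4) the linear terms contribute $O(N/\sqrt n)$. Therefore
$$
N\mathcal E(x)\ge N\mathcal E(\bar x)+\mathbb E\max_\Omega U^{\bar x}-C_kN/\sqrt n-o(N).
$$
Let $n\to\infty$. ∎

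*Factorized states.* Let $m(\sigma)=(\operatorname{Tr}\sigma S_i)_{i\le N}$. Fix a tensor factor of the one-site space that contains the spin and whose dimension does not depend on $N$. Unless stated otherwise, it is the whole one-site space. Call $\sigma$ *factorized* if its marginals on these factors satisfy
$$
N^{-p}\sum_{|I|=p}\Big\|\sigma_I-\bigotimes_{i\in I}\sigma_i\Big\|_1^2\le N^{-1/8},\qquad 2\le p\le P.
$$
The next lemma is the conditioning argument of [23, 6].

**Lemma 4.** *For any state $\rho$, one can replace these factors by maximally mixed states on at most $N^{1/4}$ sites so that the result is a mixture $\sum_\alpha p_\alpha\sigma_\alpha$ with $\sum p_\alpha\operatorname{Ent}\sigma_\alpha\ge\operatorname{Ent}\rho-o(N)$, in which factorized states have total weight $1-o(1)$.*

**Proof.** Apply a fixed informationally complete measurement to the factors in uniformly random order. The mean conditional entropy $a_k$ of outcome $k+1$ given the previous outcomes is bounded and nonincreasing. Thus $a_k-a_{k+P}=O(N^{-1/4})$ for some $k\le N^{1/4}$. By the chain rule and Pinsker's inequality, given the first $k$ outcomes, the next $P$ are independent up to a mean square total variation error $O(N^{-1/4})$. Outcome probabilities determine a state linearly, so the same bound holds for the reduced states.

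Fix a choice of the first $k$ sites for which this bound holds. Let $\alpha$ be their outcomes, and let $\sigma_\alpha$ be the conditional state with the measured factors made maximally mixed. Markov's inequality gives the factorization. The entropy bound follows from subadditivity, because $\alpha$ has entropy $O(k)$. ∎

By (2.5), the replacement changes the energy by $o(N)$. The same will be true for every Hamiltonian below.

Fix $\kappa\in(0,1)$. Put $\mathcal E_\kappa(X)=\mathcal E(X)+\kappa\mathbb E|X|^2$ and
$$
F_N^\kappa(h)=\frac1N\mathbb E\max_\rho\big(\operatorname{Ent}\rho+\operatorname{Tr}\rho H_N+\kappa N\|m(\rho)\|^2\big),
$$
$$
\Gamma(\sigma)=\frac1N\big(\operatorname{Ent}\sigma+\operatorname{Tr}\sigma H_N-U_N(m(\sigma))\big).
$$

**Lemma 5.** *With high probability, every factorized $\sigma$ satisfies*
$$
\Gamma(\sigma)+\mathcal E_\kappa(m(\sigma))\le F_N^\kappa(h)+o(1). \tag{2.6}
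$$
*There are nonrandom $x^N\in\mathbb B^N$ such that, with high probability, every permutation of $x^N$ is within $o(1)$ of $m(\sigma)$ for some factorized $\sigma$ that attains (2.6) up to $o(1)$.*

**Proof.** Round magnetizations to a $1/N$-net of $\mathbb B$. Let $\Gamma_x$ be the supremum of $\Gamma$ over factorized states with rounded magnetization $x$. The coefficient of $g_I$ in $N\Gamma(\sigma)$ is $N^{-(p-1)/2}(\operatorname{Tr}\sigma S_I-m(\sigma)_I)$. Hence the squared Lipschitz constant of $N\Gamma_x$ in the disorder is $O(N^{7/8})$. There are $e^{O(N\log N)}$ choices of $x$, so $\max_x|\Gamma_x-\mathbb E\Gamma_x|\to0$ in probability. Also, $\mathbb E\Gamma_x$ is invariant under permutations of $x$.

By (2.4) and Proposition 1, the maximum of $U_N/N$ over permutations of $x$ is $\mathcal E(x)+o(1)$, uniformly in $x$. Choosing the best permutation gives
$$
F_N^\kappa\ge\max_x\big(\mathbb E\Gamma_x+\mathcal E_\kappa(x)\big)-o(1).
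$$
Lemma 4 and the convexity of $\|m(\rho)\|^2$ give the reverse inequality. Let $x^N$ be a maximizer. ∎

*Centered models.* Attach to each site the probes $(S^a,\omega)$, for $a\le r$ and $\omega=0,\dots,n$, with strength $\eta\le\kappa/(n+1)$. The numbers $n$ and $\eta$ depend only on $\kappa$ and will be chosen in Proposition 4. Call the new one-site Hamiltonian $h_1$.

The function $F^+(h')=\limsup_NF_N^\kappa(h')$ is convex and $1$-Lipschitz in the Hilbert–Schmidt norm $|\cdot|$. In the spirit of the contact point arguments of [19], let $h_*$ maximize $F^+(h')-\eta^{-2}|h'-h_1|^2$. Then $|h_*-h_1|\le\eta^2$ and, with $\rho_*=2\eta^{-2}(h_*-h_1)$,
$$
F^+(h_*+W)\le F^+(h_*)+\operatorname{Tr}\rho_*W+\eta^{-2}|W|^2. \tag{2.7}
$$
From now on the one-site Hamiltonian is $h_*$, and $F^+=F^+(h_*)$. Note that $|F_N^\kappa(h_*)-F_N|\le C\kappa$. Constants $C_*$ may depend on $\kappa$, $n$, $\eta$ and $h_*$, but on nothing introduced below.

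Let $L=C_0/\kappa$ for a large constant $C_0$. A *centering* consists of a number $e_0$ and finitely many types $c$, with probabilities $w_c>0$, centers $m_c\in\mathbb B$, fields $\lambda_c\in\mathbb R^r$ and penalties $L_c\ge L$. We write $\mathbb E_c$ for the average over types and require that
$$
\mathcal E_\kappa(m_c+M_c)\ge e_0+\mathbb E_c\lambda_c\cdot M_c-\tfrac12\mathbb E_cL_c|M_c|^2\quad\text{whenever all }m_c+M_c\in\mathbb B. \tag{2.8}
$$
Give the sites independent types $c_i$. Put $m=(m_{c_i})_i$, $S_i^\circ=S_i-m_{c_i}$ and $\widehat M_c=(w_cN)^{-1}\sum_{c_i=c}S_i^\circ$. The centered model is
$$
H_N^\circ=U^m(S)+\sum_i(h_{*,i}+\lambda_{c_i}\cdot S_i^\circ)-N\,\mathbb E_cL_c|\widehat M_c|^2 .
$$
Set
$$
V(\sigma)=e_0+\frac1N(\operatorname{Ent}\sigma+\operatorname{Tr}\sigma H_N^\circ),\qquad B_N=\mathbb E\max_\sigma V(\sigma),
$$
and let $\bar\sigma$ be the average one-site marginal of $\sigma$.

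**Proposition 2.** (i) *For any centering, $B_N\le F_N^\kappa(h_*)+o(1)$. With high probability, every factorized $\sigma$ satisfies*
$$
\|m(\sigma)-m\|^2+|\bar\sigma-\rho_*|^2\le C_*\big(F^+-V(\sigma)\big)+o(1). \tag{2.9}
$$

(ii) *There are centerings for which $\limsup B_N$ is arbitrarily close to $F^+$, all $L_c=L$, $e_0=\mathcal E_\kappa(m_c)$, $\mathbb E_c|\lambda_c|^2\le C$ and*
$$
\mathcal E_\kappa(m_c+M_c)\ge e_0+\mathbb E_c\lambda_c\cdot M_c-C\,\mathbb E_c|M_c|^2\quad\text{if }\mathbb E_c|M_c|^2\le4r. \tag{2.10}
$$

**Proof.** (i) Let $x=m(\sigma)$, let $\bar x=m+M$ be its average over each type, and let $z=x-\bar x$. Since $U^m-U_N$ is affine,
$$
V(\sigma)=e_0+\Gamma(\sigma)+N^{-1}U^m(x)+\mathbb E_c\lambda_c\cdot M_c-\mathbb E_cL_c\operatorname{Tr}\sigma|\widehat M_c|^2+o(1). \tag{2.11}
$$
Here $\operatorname{Tr}\sigma|\widehat M_c|^2=|M_c|^2+o(1)$ by factorization. By (2.4) and Lemma 3,
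$$
N^{-1}U^m(x)\le\mathcal E(x)-\mathcal E(\bar x)+C\|M\|^2+C\|M\|\|z\|+o(1).
$$
Together with (2.8) and the choice of $L$, this gives
$$
V(\sigma)\le\Gamma(\sigma)+\mathcal E_\kappa(x)-\frac\kappa2\|x-m\|^2+o(1).
$$
The bound on $B_N$ now follows from (2.6) and Lemma 4. By Lipschitz continuity, (2.6) holds uniformly over bounded sets of one-site Hamiltonians. Apply it at $h_*+W$ with $W=\eta^2(\bar\sigma-\rho_*)/2$, and use (2.7). This proves (2.9).

(ii) Take a subsequence along which $F_N^\kappa(h_*)\to F^+$ and the empirical measures of $x^N$ from Lemma 5 converge to some $\mu$. Partition $\mathbb B$ into cells of diameter at most $\varepsilon$ with $\mu$-null relative boundaries. The types are the cells of positive mass, $w_c$ is that mass, and $m_c$ is a point of the cell.

By (2.4), the function $M\mapsto\mathcal E_\kappa(m_c+M_c)+C\mathbb E_c|M_c|^2$ is convex and Lipschitz on a fixed ball, being a limit of maxima of such functions. A subgradient $\lambda$ at zero satisfies (2.10), and hence (2.8). Some permutation of $x^N$ puts all but $o(N)$ coordinates in the cell of their type. For the corresponding state from Lemma 5, (2.11) gives $V(\sigma)\ge F^+-C\varepsilon-L\varepsilon^2-o(1)$. ∎

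*The Aizenman–Sims–Starr scheme.* We now compute the increments of the centered model, as in [2]. Write
$$
U^m(S)=\sum_{p,\,|I|=p}N^{-(p-1)/2}g_I\cdot\mathcal R_I,\qquad \mathcal R_I=\sum_{A\subset I,\ |A|\ge2}S^\circ_A\otimes m_{I\setminus A},
$$
with tensor factors in the order of the sites. This is an interaction of the form (1.1) in the $2r$ operators $\widehat S_i=(S_i^\circ,m_{c_i})$. Let $\Xi$ and $\Theta$ be its polynomials (1.2). They do not depend on the centering.

Let $G$ be a $2r\times2r$ kernel with entries bounded by $4$, and let $y\in\mathbb R^r$. Define $[\,\cdot\,]_{c,y,G}$ by (1.4), with $\wideh S$ replaced by $\widehat S$ as the spin, with kernel $\nabla\Xi(G)$, and with Hamiltonian $h_*+(\lambda_c+y)\cdot S^\circ$. Lemma 1 applies to this bracket. Let $\langle\cdot\rangle_{c,y,G}$ be its normalization, let $\rho_{c,y,G}$ be the corresponding one-site state, and put
$$
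f_c(y,G)=\log[1]_{c,y,G}+\frac{|y|^2}{4L_c}.
$$

**Proposition 3.** *For any centering and $\delta\in(0,1)$, there is a sequence $\widetilde B_N$ with $|\widetilde B_N-B_N|\le C\delta^2$ and the following property. Along any subsequence on which $\widetilde B_N\ge F^+-\delta$, the limit points of $(N+1)\widetilde B_{N+1}-N\widetilde B_N$ are within $C_*\delta^{3/2}$ of the convex hull of the numbers*
$$
e_0+\mathbb E_cf_c(y_c,G)-\frac12\int_0^1\Theta(G),
$$
*where $((y_c),G)$ ranges over the pairs that satisfy*
$$
\begin{aligned}
&\big\|G-\mathbb E_c\langle\widehat S(0)\widehat S(\cdot)^{\mathsf T}\rangle_{c,y_c,G}\big\|_\infty+\big(\mathbb E_c|\nabla_yf_c(y_c,G)|^2\big)^{1/2}\le C_*\delta,\\
&\mathbb E_c|\langle S^\circ\rangle_{c,y_c,G}|^2+|\mathbb E_c\rho_{c,y_c,G}-\rho_*|^2\le C_*\delta .
\end{aligned} \tag{2.12}
$$

**Proof.** Let $(a_j,b_j,\omega_j)_{j\ge1}$ list each element of $\{1,\dots,2r\}^2\times\{0,1,\dots\}$ infinitely often, and put $\eta_j=\delta^22^{-j}$. At every site, for $j\le N$, attach a further probe $(\widehat S^{a_j},\omega_j)$ of strength $\eta_j$, and add
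$$
\eta_j^2\widehat S^{b_j}(u_j\psi_j+\bar u_j\psi_j^*),\qquad u_j\in\mathbb C,\ |u_j|\le1.
$$
Also add a field $\delta^2v_c\cdot S^\circ$ with $|v_c|\le1$. Let $\widetilde B_N$ be the perturbed version of $B_N$, averaged over independent uniform parameters $u=((u_j),(v_c))$.

By equicontinuity, we may pass to a subsequence along which the perturbed free energies converge uniformly in $u$. The limit is convex, so all its partial derivatives exist for almost every $u$. Fix such a $u$. Gaussian integration by parts bounds the increments by a constant depending on the centering. By Fatou's lemma, it suffices to treat this $u$, and we may pass to further subsequences.

For $N'\in\{N,N+1\}$ and $\ell\in[N,N+1]$, let system $(N',\ell)$ have $N'$ sites, with $\ell$ replacing $N$ in the normalization of the couplings and of the penalty. Changing the number of probes from $N$ to $N+1$ costs $O(N2^{-N})$, so we use $N$ probes throughout. Steps 1–3 hold in all these systems, for any sequence $\ell=\ell_N$.

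*Step 1: concentration of averages.* The free energies of these systems converge in probability to the same limit. This follows from Gaussian concentration and bounded differences in the types. Let $O$ be the average of one-site operators conjugate to one real coordinate of $u$, and let $o$ be the corresponding partial derivative of the limit. By the variational principle, any state that is optimal up to $o(N)$ gives $O$ the mean $o+o(1)$.

Apply Lemma 4 to the Gibbs state, with a tensor factor on which $O$ acts. Most $\sigma_\alpha$ are optimal up to $o(N)$ and factorized, so $O$ has mean $o+o(1)$ and variance $o(1)$ in them. Thus $\langle(O-o)^2\rangle\to0$ in probability. In particular, $\widehat M_c$ concentrates at a constant vector $M_c$, and $N^{-1}\sum_i\widehat S_i^{b_j}\psi_{j,i}$ concentrates at a constant $o_j$.

*Step 2: small overlaps.* Let $\rho$ be the Gibbs state with the new probes traced out. Subadditivity of entropy gives $V(\rho)\ge F^+-C\delta$ with high probability. By Lemma 4 and (2.9),
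$$
\sum_\alpha p_\alpha\big(\|m(\sigma_\alpha)-m\|^2+|\bar\sigma_\alpha-\rho_*|^2\big)\le C_*\delta .
$$
Hence $\mathbb E_c|M_c|^2+|\bar\rho-\rho_*|^2\le C_*\delta$. For factorized $\sigma$, the tensor $(\operatorname{Tr}\sigma\mathcal R_I)_{|I|=p}$ is approximately a Taylor remainder. Its normalized Euclidean norm is at most $C\|m(\sigma)-m\|^2+o(1)$. The triangle inequality therefore gives
$$
\mathbb E\,N^{-p}\sum_{|I|=p}|\langle\mathcal R_I\rangle|^2\le C_*\delta^2+o(1). \tag{2.13}
$$

*Step 3: concentration of the self-overlap.* For $\tau_l\in(0,1)$, let $\mathcal C_N(\mathbf t,\boldsymbol\tau)$ be the average over distinct sites $i_1,\dots,i_k$ of
$$
\Big\langle\bigotimes_{l\le k}\widehat S_{i_l}(t_l)\widehat S_{i_l}(t_l+\tau_l)^{\mathsf T}\Big\rangle .
$$
We claim that there is a kernel $G$, the same for all our systems, such that
$$
\mathcal C_N(\mathbf t,\boldsymbol\tau)\to\bigotimes_{l\le k}G(\tau_l)\quad\text{in probability, for all }\mathbf t,\boldsymbol\tau. \tag{2.14}
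$$

Operators at distinct sites commute, so $\mathcal C_N$ is continuous when their times cross. A time derivative replaces $\widehat S_i$ by its commutator with the Hamiltonian. Apart from a bounded term, this commutator has $O(N^{p-1})$ Gaussian terms of size $N^{-(p-1)/2}$ for each $p$. Gaussian integration by parts and (2.1) show that $\mathbb E\,\mathcal C_N$ and $\mathbb E\,\mathcal C_N\otimes\overline{\mathcal C_N}$ are Lipschitz in all time variables, uniformly in $N$. So $\mathcal C_N$ is equicontinuous in $L^2$.

Let $\mathbf X$ be a product of spin operators at fixed times different from $t$. By (2.3), Step 1 and (2.2),
$$
\int_0^1k_{\omega_j}(\tau)\frac1N\sum_i\langle\widehat S_i^{b_j}(t)\widehat S_i^{a_j}(t+\tau)\,\mathbf X\rangle\,d\tau=\frac{o_j}{\eta_j}\langle\mathbf X\rangle+O(\eta_j)+o(1),
$$
uniformly in the sites on which $\mathbf X$ acts. Each triple occurs with arbitrarily small $\eta_j$. Taking $\mathbf X=1$ shows that $\mathbb E\,\mathcal C_N$ converges for $k=1$, and we call the limit $G$. Applying the identity to one factor at a time proves (2.14) after integration against $\prod_lk_{\omega_l}(\tau_l)$, for distinct $t_l$. Density of these functions and equicontinuity prove the claim.

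*Step 4: adding a site.* Add a site $0$ of type $c$ to system $(N,N)$, obtaining system $(N+1,N)$. Let $Z$ be the ratio of the partition functions, and let $\mathbb E_0$ integrate over the new couplings. The penalty contributes $-2L_c\widehat M_c\cdot S_0^\circ+O(1/N)$. Put $y_c=-2L_cM_c$ and include $y_c\cdot S_0^\circ$ in the Hamiltonian of the decoupled site.

Expand in the new couplings and in the rest of the penalty, and apply Wick's formula. By (2.1), a term with $k$ contractions and $l$ penalty factors is at most $C_1^{k+l}/(k!\,l!)$, with $C_1$ independent of $N$. Terms with $l\ge1$ tend to zero by Step 1 and (2.2). By (2.14), each contraction converges to $\widehat S_0(t)\cdot\nabla\Xi(G(t'-t))\widehat S_0(t')$. Hence, for products $\mathbf X$ at site $0$, in probability,
$$
\log\mathbb E_0Z=\log[1]_{c,y_c,G}+O(\delta^2)+o(1),\qquad
\frac{\mathbb E_0Z\langle\mathbf X\rangle}{\mathbb E_0Z}=\langle\mathbf X\rangle_{c,y_c,G}+O(\delta^2)+o(1). \tag{2.15}
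$$
The errors $O(\delta^2)$ come from removing the perturbation at site $0$.

Let $Y=\log Z-\mathbb E_0\log Z$. Its squared gradient in the new couplings is at most
$$
C\sum_pN^{-(p-1)}\sum_{|I|=p,\ I\ni0}|\langle\mathcal R_I\rangle|^2\le C,
$$
so $Y$ is sub-Gaussian with a constant $C$. The Gaussian Poincaré inequality, symmetry between sites and (2.13) give $\mathbb EY^2\le C_*\delta^2+o(1)$. By Hölder's inequality,
$$
0\le\log\mathbb E_0e^Y\le\mathbb E_0Y^2e^{|Y|}\le C(\mathbb E_0Y^2)^{3/4},\qquad
\mathbb E_0\Big|\frac Z{\mathbb E_0Z}-1\Big|\le C(\mathbb E_0Y^2)^{1/2}.
$$
Therefore
$$
\mathbb E\log Z=\mathbb E_c\log[1]_{c,y_c,G}+O(C_*\delta^{3/2})+o(1).
$$
Moreover, the conditional mean of $\langle\mathbf X\rangle$ given the type differs from $\langle\mathbf X\rangle_{c,y_c,G}$ by an error whose root mean square over types is at most $C_*\delta$.

Use symmetry between sites, with $\mathbf X$ equal to $\widehat S_0(0)\widehat S_0(t)^{\mathsf T}$, to $S_0^\circ$, or to a one-site observable. Since $\nabla_yf_c(y_c,G)=\langle S^\circ\rangle_{c,y_c,G}-M_c$, this and Step 2 prove (2.12).

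*Step 5: changing the normalization.* Differentiate the expected log partition function of system $(N+1,\ell)$ in $\ell$. The penalty contributes $\mathbb E_cL_c|M_c|^2+o(1)$, and $L_c|M_c|^2=|y_c|^2/(4L_c)$. Gaussian integration by parts shows that the couplings contribute
$$
-\frac12\sum_p(p-1)\ell^{-p}\sum_{|I|=p}\mathbb E\int_0^1\Big(\langle(\gamma\cdot\mathcal R_I)(0)(\gamma\cdot\mathcal R_I)(t)\rangle-\langle\gamma\cdot\mathcal R_I\rangle^2\Big)dt,
$$
where $\gamma$ is an independent copy of $g_p$. By (2.14) and (2.13), this is $-\frac12\int\Theta(G)+O(C_*\delta^2)+o(1)$. Integrate over $\ell\in[N,N+1]$ and add the result of Step 4. ∎

*Rigidity of the one-spin problem.* Consider a centering with all $L_c=L$. By Lemma 1, $f_c(\cdot,G)$ is strongly convex. Its minimizer $y_c(G)$ has bounded derivatives in $G$, with bounds depending only on $L$. Evaluating the brackets at this minimizer, put
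$$
T(G)=\mathbb E_c\langle\widehat S(0)\widehat S(\cdot)^{\mathsf T}\rangle,\qquad \rho(G)=\mathbb E_c\rho_{c,y_c(G),G},\qquad M_c(G)=\langle S^\circ\rangle,
$$
$$
\Psi(G)=\mathbb E_c\min_yf_c(y,G),\qquad \Phi(G)=\Psi(G)-\frac12\int_0^1\Theta(G).
$$
Call $G$ a *$\delta$-solution* if
$$
\|T(G)-G\|_\infty\le\delta,\qquad \mathbb E_c|M_c(G)|^2+|\rho(G)-\rho_*|^2\le\delta.
$$
We have $|y_c-y_c(G)|\le2L|\nabla_yf_c(y_c,G)|$. So (2.12) implies that $G$ is a $C_*\delta$-solution, and the corresponding number in Proposition 3 is $e_0+\Phi(G)+O(C_*\delta^2)$.

**Proposition 4.** *One can choose $n$ and $\eta$, depending only on $\kappa$, so that any two $\delta$-solutions with $\delta\le1$ satisfy*
$$
\|G-G'\|_\infty\le C_*\sqrt\delta,\qquad |\Phi(G)-\Phi(G')|\le C_*\delta^{3/2}.
$$

**Proof.** Let $\Delta=G-G'$ and $\Delta'=T(G)-T(G')$. Constants $C_L$ depend on $L$, but not on $n$ or $\eta$. Lemma 1 gives $\|\Delta'\|_\infty\le C_L\|\Delta\|_1$, so
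$$
\|\Delta\|_\infty\le C_L\|\Delta'\|_1+C_L\delta. \tag{2.16}
$$

Differentiate $T$ along the segment from $G'$ to $G$, and expand the brackets by (1.4). In each term, the integration times have a bounded density. The region where one of them is within $a$ of $\tau$ contributes $O(a)$ times their number, and (2.2) applies outside this region. Thus the functions $\Delta'/\|\Delta\|_\infty$ are bounded and equicontinuous on compact subsets of $(0,1)$, with bounds depending only on $L$. They therefore lie in a fixed compact subset of $L^1$. For every $\varepsilon>0$, there are then $n$ and $C_\varepsilon$ such that
$$
\|\Delta'\|_1\le\varepsilon\|\Delta\|_\infty+C_\varepsilon\max_{\omega\le n}\Big|\int_0^1k_\omega\Delta'\Big|. \tag{2.17}
$$

Apply Lemma 2 to every term of (1.4), for the probe $(S^a,\omega)$. This gives
$$
\operatorname{Tr}\rho(G)S^b\psi=\eta\int_0^1k_\omega(\tau)\,\mathbb E_c\langle S^b(0)S^a(\tau)\rangle\,d\tau+\operatorname{err}(G).
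$$
The error in Lemma 2 does not depend on the number of factors of $\mathbf X$. It therefore persists under differentiation in $G$ and $y$, and $\operatorname{err}$ is $C_L\eta^2$-Lipschitz in $G$.

The matrix $\mathbb E_c\langle S(0)S(\tau)^{\mathsf T}\rangle$ is the sum of the four $r\times r$ blocks of $T(G)$. The lower right block does not depend on $G$, and the off-diagonal blocks are $O(\sqrt\delta)$. Hence
$$
\max_{\omega\le n}\Big|\int_0^1k_\omega\Delta'\Big|\le C_*\sqrt\delta+C_L\eta\|\Delta\|_\infty. \tag{2.18}
$$
Choose $\varepsilon$ small, which fixes $n$, and then $\eta$ small. Then (2.16)–(2.18) give $\|\Delta\|_\infty\le C_*\sqrt\delta$.

Finally,
$$
d\Phi(G)[\Delta]=\frac12\int_0^1\nabla^2\Xi(G)[\Delta]\cdot(T(G)-G).
$$
At both ends of the segment this is $O(\delta\|\Delta\|_\infty)$. The third derivative along the segment is at most $C_L\|\Delta\|_\infty^3$. The trapezoid rule gives $|\Phi(G)-\Phi(G')|\le C_*\delta^{3/2}$. ∎

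*Identifying the limit.* We will use the following observation twice. Suppose that $X$ and a finitely valued $Y$ have the same second moments. Then, for any $X'\in L^2$, there is a finitely valued $Y'$ with
$$
\mathbb EY'Y'^{\mathsf T}=\mathbb EX'X'^{\mathsf T},\qquad \|Y'-Y\|_{L^2}=\|X'-X\|_{L^2}. \tag{2.19}
$$
Indeed, extend the isometry $X^a\mapsto Y^a$ to the coordinates of $X'$, using $r$ independent random signs. The coordinates of $Y'$ lie in a finite dimensional space that depends only on $Y$. Hence $Y'$ is uniformly close to $Y$ when $X'$ is close to $X$ in $L^2$.

**Proof of Theorem 1.** *Step 1: the value of the limit.* For small $\delta$, take a centering from Proposition 2(ii) with $\limsup B_N\ge F^+-\delta^2$. Then $\limsup\widetilde B_N=F^++O(\delta^2)$. Call $N$ good if $\widetilde B_N\ge F^+-\delta$. By Propositions 3 and 4, there is a $C_*\delta$-solution $G$ such that, with $a=e_0+\Phi(G)$,
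$$
\widetilde B_{N+1}-\widetilde B_N=\frac{a-\widetilde B_N+O(C_*\delta^{3/2})}{N+1}\quad\text{for all large good }N.
$$
We must have $a\ge F^+-C_*\delta^{3/2}$. Otherwise the sequence would decrease at a nonsummable rate whenever it was close to its upper limit, which is impossible.

For small $\delta$, it follows that the successor of a large good $N$ is good. So all large $N$ are good, and all limit points of $\widetilde B_N$ are within $C_*\delta^{3/2}$ of $a$. In particular,
$$
\liminf B_N\ge F^+-C_*\delta^{3/2},\qquad |F^+-e_0-\Phi(G)|\le C_*\delta^{3/2}. \tag{2.20}
$$
Since $\delta$ is arbitrary, Proposition 2(i) gives $F_N^\kappa(h_*)\to F^+$. Since $\kappa$ is arbitrary, $F_N$ converges to a limit $F$, and $|F-F^+|\le C\kappa$.

*Step 2: optimality for convex $\xi$.* Let $Y$ be finitely valued in $\mathbb B$, with the same second moments as $m_c$, and assume $\delta\le1/2$. Define a new centering as follows. The old types have weights $(1-\delta)w_c$ and keep their centers, fields and penalties. New types, of total weight $\delta$, have centers distributed as $Y$, fields $2\kappa Y$ and a very large penalty. Put
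$$
e_0'=(1-\delta)e_0+\delta\,\mathcal E_\kappa(Y)-\kappa\delta .
$$

To check (2.8), displace the old centers by $M$ and the new ones by $M'$. Use (2.19) to replace $Y+M'$ by a vector with the second moments of $m_c+M_c$. By Proposition 1, the value of $\mathcal E$ at the displaced mixture is at least
$$
(1-\delta)\mathcal E(m_c+M_c)+\delta\,\mathcal E(Y)-C\sqrt\delta\,(\|M\|_{L^2}+\|M'\|_{L^2}).
$$
The error term is at most $\kappa\delta+C\kappa^{-1}(\|M\|_{L^2}^2+\|M'\|_{L^2}^2)$. So (2.8) follows from (2.10), provided $C_0$ and the new penalty are large.

As a trial state, take the old Gibbs state on the sites of old types, tensored with a product state having the prescribed magnetizations on the other sites. The new couplings have mean zero in this state, and the old ones are rescaled by $1+O(\delta)$. By (2.5) and (2.20), the new free energy is at least $F^+-C_*\delta$ for all large $N$.

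Apply Proposition 3 to the new centering, with $C_*\delta$ in place of $\delta$. Dropping the new types changes the averages in (2.12) by $O(\delta)$. So every resulting kernel $G'$ is a $C_*\delta$-solution for the old centering. Let $\Psi_Y(G')$ be the average over new types of $\inf_y\log[1]_{c,y,G'}$. It is Lipschitz in $G'$ and is a lower bound for the average of $f_c$ over these types. The new free energy has upper limit at most $F^+$, so Proposition 4 gives
$$
F^+\ge e_0'+\Phi(G)+\delta\big(\Psi_Y(G)-\Psi(G)\big)-C_*\delta^{3/2}.
$$
Subtracting (2.20) and dividing by $\delta$, we obtain
$$
\mathcal E(Y)+\Psi_Y(G)\le\mathcal E(m_c)+\Psi(G)+\kappa+C_*\sqrt\delta. \tag{2.21}
$$

*Step 3: undoing the centering.* Choose $\delta$ so small that all errors $C_*\sqrt\delta$ are at most $\kappa$. By Lemma 1, removing the probes changes the one-spin quantities by $O(\kappa)$, uniformly in the fields. Let $D$ be the upper left block of $G$ and $s=\mathbb E_cm_cm_c^{\mathsf T}$. Then $G=\operatorname{diag}(D,s)+O(\kappa)$. With $K$ as in (1.5) and $J(t)=\nabla^2\xi(s)[D(t)]$, the definition of $\mathcal R_I$ gives, at $\operatorname{diag}(D,s)$,
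$$
\nabla\Xi=\begin{pmatrix}K&K-J(t)\\K-J(t)&K-J(t)\end{pmatrix},\qquad \Theta=\theta(s+D)-\theta(s)-J(t)\cdot s.
$$
Substitute this in (1.4), and write $J=\int_0^1J(t)dt$. For any center $m_c$ and any $y$,
$$
\log[1]_{c,y,G}=\varphi_K(\Lambda_c)-\Lambda_c\cdot m_c-\tfrac12m_c\cdot Jm_c+O(\kappa),\qquad \Lambda_c=\lambda_c+y-Jm_c.
$$
Take $y=y_c(G)=-2LM_c(G)$, which is $O(\kappa)$ in $L^2$. The terms containing $J\cdot s$ cancel in $\Phi$, and (2.20) becomes
$$
F=\mathcal E(m_c)+\mathbb E_c\big(\varphi_K(\Lambda_c)-\Lambda_c\cdot m_c\big)-\frac12\int_0^1\big(\theta(s+D)-\theta(s)\big)+O(\kappa). \tag{2.22}
$$
The definition of a $\delta$-solution gives (a), and (2.10) gives (b), both with errors $O(\kappa)$. The first equation of (a) holds in the $L^2$ sense. For convex $\xi$, (2.21) says that $\mathcal P(Y,D)\le F+C\kappa$.

*Step 4: letting $\kappa\to0$.* The fields $\Lambda_c$ are bounded in $L^2$, and the kernels are bounded and locally equicontinuous. Along a subsequence, $(m_c,\Lambda_c)$ converges in law to some $(m,\Lambda)$, and $D$ converges pointwise to a kernel. Lemma 1 gives (a) in the limit. It also gives (b) for bounded continuous $f$, and hence for all $f$. Since $m=\nabla\varphi_K(\Lambda)$, the limit of (2.22) is $F=\mathcal P(m,D)$.

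It remains to prove (c). By (2.19) and the continuity of $\varphi_K^*$ in the interior of $\mathbb B$, we have $\mathcal P(Y,D)\le F$ for every finitely valued $Y$ in the interior with second moments $s$.

The function $\varphi_K$ is convex and analytic, and it differs by a bounded amount from the support function of $\mathbb B$. Hence $m$ lies in the interior of $\mathbb B$. By Carathéodory's theorem and (2.19), every positive semidefinite matrix near $s$ is the second moment matrix of a finitely valued interior vector.

Given $X$ as in (c), let $X_k$ be $(1-1/k)$ times its conditional expectation on a finite partition of $\mathbb B$ with mesh $1/k$. Then $X_k$ is interior, its second moments $s_k\le s$ converge to $s$, and $\limsup\mathbb E\varphi_K^*(X_k)\le\mathbb E\varphi_K^*(X)$ by convexity. With probability $\varepsilon$, replace $X_k$ by a finitely valued interior vector with second moments $s_k+(s-s_k)/\varepsilon$. The result has second moments $s$. Letting $k\to\infty$ and then $\varepsilon\to0$ gives $\mathcal P(X,D)\le F$. ∎

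**Proof of Theorem 2.** For $k\ge1$, attach to each site the probes $(S^a,\omega)$, for $a\le r$ and $\omega=0,\dots,k$, with strength $k^{-2}$. By Theorem 1, the limiting free energy $F$ exists and is a convex function of the one-site Hamiltonian. Add a one-site term of norm at most $k^{-4}$ to reach a point of differentiability. The total coupling has norm $O(1/k)$. By convexity, the expected one-site Gibbs marginal converges to $\nabla F$.

Run the proof of Theorem 1 for this model. By (2.7) and convexity, $\rho_*$ is the gradient of $F^+$ at $h_*$. Its restriction to the present one-site space is therefore a subgradient of $F$ up to an additive error $C\kappa$, and it tends to $\nabla F$ as $\kappa\to0$. Since $|\rho(G)-\rho_*|\le\kappa$, we can choose $\kappa\le k^{-2}$ so that the averaged one-spin state of Step 3 is within $k^{-4}$ of $\nabla F$ in trace norm.

Let $Q_N^k$ be the autocorrelation function in Theorem 2 for this model, and let $s_k,D_k$ be the data from Step 3. Apply Lemma 2 to the $N$-spin system and to the one-spin bracket. This gives
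$$
\limsup_{N\to\infty}\Big|\int_0^1k_\omega(Q_N^k-s_k-D_k)\Big|\le Ck^{-2}\qquad\text{for all }\omega\le k.
$$
The same data satisfy the conclusions of Step 3 for the original model, with errors $O(1/k)$. By Step 4, a subsequence converges to a triple as in Theorem 1. Let $k=k(N)$ tend to infinity slowly along this subsequence. Density of the functions $k_\omega$ and the equicontinuity in (2.2) give $Q_N^{k(N)}(t)\to s+D(t)$ for all $t\in(0,1)$. ∎
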